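\documentclass[reqno, oneside]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title{Severi's bound for plane models of special curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The minimal degree of a plane model of a general curve of genus $g$ is $[2(g+4)/3]$. We prove that every non-hyperelliptic curve which does not cover a curve of positive genus has a plane model of at most this degree. More generally, such a curve maps birationally to $\PP^r$ within the Brill--Noether bound for every $r\ge 2$. For arbitrary curves we show that there is a plane model of degree at most $3g/4+5$ unless the curve is a double cover, and we determine all curves without a plane model of degree at most $4g/5+5$.
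\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\CC$. Let $X$ be a smooth curve of genus $g\ge2$. For $r\ge 2$, let $s_X(r)$ be the least degree of a non-degenerate curve in $\PP^r$ birational to $X$. One always has $s_X(2)\le g+2$, while for a general curve
\[
s_X(2)=\Big[\frac{2(g+4)}{3}\Big];
\]
cf.~Severi~\cite{Severi}. By the existence theorem of Brill--Noether theory, every curve carries a net of this degree. On a special curve, however, the net may be composed with a covering, and then it gives no plane model. The problem is to find out which curves exceed Severi's bound.

Some double covers do. Hyperelliptic curves have $s_X(2)=g+2$, and bi-elliptic curves of genus $g\ge4$ have $s_X(2)=g+1$; Coppens--Martens~\cite{CM00}. For a double cover of a curve $Y$ of genus $h\ge2$ with $g\ge 8h+2$, Shin~\cite{Shin} proved
\[
g-2h+1+\gon(Y)\le s_X(2)\le g-2h-1+2\gon(Y);
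\]
see also Harui--Kato--Ohbuchi~\cite{HKO}. Conversely, Keem--Martens~\cite[3.2]{KM} showed that a curve with $s_X(2)=g+2-t$ is a double cover of a curve of genus at most $t$, once $g$ is large enough with respect to $t$. Much is known about birational series on trigonal, $4$-gonal and \emph{general} $k$-gonal curves; \cite{MS, CM00, CM99, CJLLV}. But as far as we know, no bound $s_X(2)\le cg+O(1)$ with $c<1$ has been available for all curves other than double covers.

We prove Severi's bound itself, and its analogue in $\PP^r$, under a hypothesis which allows $X$ to be very special in the sense of Brill--Noether theory. We also prove linear bounds for the remaining curves.

\begin{maintheorem}
Let $X$ be a smooth non-hyperelliptic curve of genus $g$.
\begin{enumerate}[(a)]
\item If $X$ has no covering map onto a curve of positive genus, for instance if its Jacobian is simple, then
\[
s_X(2)\le \Big[\frac{2(g+4)}{3}\Big],\qquad\text{and}\qquad s_X(r)\le g+r-\Big[\frac{g}{r+1}\Big]\quad\text{for all } r\ge2 .
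\]
\item If $X$ is not a double cover, then $s_X(2)\le \frac34g+5$. More generally, if $\nu\ge3$ and every covering from $X$ onto a curve of positive genus has degree at least $\nu$, then
\[
s_X(2)\le \frac{2\nu}{3\nu-1}\,g+5 .
\]
\item If $s_X(2)>\frac45g+5$, then $X$ is a double cover of a curve $Y$ of genus $h$, and
\[
s_X(2)=g-2h+1+\gon(Y).
\]
\end{enumerate}
\end{maintheorem}

The number $g+r-[g/(r+1)]$ is the least $d$ for which the Brill--Noether number $\rho(g,r,d)$ is non-negative. So (a) is sharp for all $g$ and $r$, and it is a birational form of the existence theorem. Parts (b) and (c) give the theorem of Keem and Martens a linear range. Write $s_X(2)=g+2-t$. Then $X$ is a double cover as soon as $g\ge4t+13$, and for $g\ge 5t+16$ the curves with a given $t$ are completely classified; Theorem~\ref{thm:c}. A general curve has $t=[g/3]$, so the slopes $4$ and $5$ cannot be lowered below $3$. We do not know whether Severi's bound holds for every curve which is not a double cover.

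The proof is enumerative. Base-point-free pencils have been found before by comparing the class of a Brill--Noether locus with the classes of its unwanted components; see Kato--Keem--Ohbuchi~\cite{KKO}. That method needs the dimensions and multiplicities of those components, which are unknown on an arbitrary curve. We use instead a divisor class which \emph{does not change when base points are added to a linear series}. If the base-point-free series form only small families, a low power of this class vanishes on the whole locus, whatever its dimension and scheme structure. In \S\ref{sec:bpf} we compute the relevant intersection numbers and deduce that every curve has large families of base-point-free series. In \S\ref{sec:severi} and \S\ref{sec:covers} we show that the families induced by coverings are too small to account for them, which gives (a) and (b). The last section treats double covers.

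\subsection*{Notations and Conventions}
Curves are smooth, irreducible and projective, except for models in $\PP^r$. A \emph{covering} is a finite morphism of curves of degree at least $2$. A linear series, possibly with base points, is \emph{simple} if it defines a map which is birational onto its image. The gonality $\gon(Y)$ is the least degree of a non-constant map $Y\to\PP^1$; thus $\gon(\PP^1)=1$. We write $[\,\cdot\,]$ for the integer part, and $[T^p]P$ for the coefficient of $T^p$ in a polynomial $P$. We put $1/n!=0$ for $n<0$. The empty set has negative dimension.

\section{Preliminaries}

Throughout, $X$ is a curve of genus $g\ge2$, and $Y$ is a curve of genus $h$ and gonality $a$. We have $h\ge 2a-3$ by the existence theorem \cite[V]{ACGH}. By Coppens--Martens~\cite{CM91}, the Clifford index of $Y$ is at least $a-3$. That is, for a line bundle $M$ on $Y$,
\begin{equation}\label{eq:cliff}
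\deg M-2h^0(M)+2\ge a-3\qquad\text{if } h^0(M)\ge2 \text{ and } h^1(M)\ge2 .
\end{equation}

\subsection{Simple series}
A non-degenerate curve in $\PP^n$, $n\ge3$, projects birationally from a general point of itself. With the Riemann--Roch theorem this gives
\begin{equation}\label{eq:project}
s_X(r)\le g+r-h^1(L)\qquad\text{if $|L|$ is simple and } h^0(L)\ge r+1 .
\end{equation}
For $r=2$ the condition on $h^0(L)$ is automatic. In particular $s_X(r)\le g+r$, and $s_X(2)\le g+1$ if $X$ is not hyperelliptic. The next lemma is a well-known consequence of Maroni's theory.

\begin{lemma}\label{lem:trigonal}
If $\gon(X)=3$, then $s_X(r)\le g+r-[g/(r+1)]$ for all $r\ge2$.
\end{lemma}

\begin{proof}
We may assume that $t=[g/(r+1)]\ge1$. Let $\pi:X\to\PP^1$ have degree $3$. Then $\pi_*K_X=\OO(-2)\oplus\OO(m_1)\oplus\OO(m_2)$ with $m_1+m_2=g-2$ and $m_2\ge m_1\ge(g-4)/3$; cf.~\cite{MS}. Hence $m_1\ge t-1$, and $L=K_X\otimes\pi^*\OO(1-t)$ has $h^1(L)=t$ and $h^0(L)=g+2-2t\ge r+1$. The sections of $\pi_*L$ generate a subsheaf of rank two with a summand of positive degree. So their ratios generate a field strictly containing $\CC(\PP^1)$, which must be $\CC(X)$. Now apply \eqref{eq:project}.
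\end{proof}

\begin{lemma}\label{lem:addpoints}
For any line bundle $B$ on $Y$ there is an effective divisor $D$ of degree $h^1(B)+3$ such that $|B(D)|$ is simple.
\end{lemma}

\begin{proof}
Adding $h^1(B)$ general points to $B$ gives a non-special bundle $N$. Fix $p_1\in Y$. Then $h^1(N(p_1-y))\le1$, with equality for only finitely many $y\in Y$. So for general $p_2$ the bundle $N(p_1+p_2-y)$ is non-special for all $y$. Hence, for any $p_3$, the series $|N(p_1+p_2+p_3)|$ defines a morphism whose fiber through $p_3$ is the reduced point $p_3$.
\end{proof}

\subsection{Dimension estimates}
The argument for the following lemma is that of Accola, Griffiths and Harris; cf.~\cite[IV, Exercises]{ACGH}.

\begin{lemma}\label{lem:dimnets}
If $e<2a$, then the simple base-point-free nets of degree $e$ on $Y$ form a subset of $G^2_e(Y)$ which is empty or of dimension at most $e-2$.
\end{lemma}

\begin{proof}
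Note that $e\le h+2$. Let $\Sigma$ be an irreducible family of such nets $V\subset H^0(M)$ on which $h^0(M)=r+1$ is constant, and let $W$ be its image in $\Pic^e(Y)$. Then $\dim\Sigma\le\dim W+3(r-2)$. If $M$ is non-special, then $r=2$ and $e=h+2$, and we are done.

Otherwise let $E$ be a sum of $r-1$ general points. By the general position theorem $|M(-E)|$ is a base-point-free pencil. By the base-point-free pencil trick, the image of $H^0(M(-E))\otimes H^0(K_YM^{-1})$ in $H^0(K_Y(-E))$ has dimension
\[
2h^1(M)-h^1(M^2(-E))=2h^1(M)-h^1(M^2).
\]
The image of the Petri map $H^0(M)\otimes H^0(K_YM^{-1})\to H^0(K_Y)$ contains this space and surjects onto $K_Y|_E$. Its annihilator is the tangent space of $W^r_e(Y)$ at $M$. Therefore
\[
\dim W\le h-2h^1(M)+h^1(M^2)-(r-1)=h^0(M^2)-3r .
\]
By Clifford's theorem $h^0(M^2)\le\max\{e+1,\,2e+1-h\}\le e+3$. Hence $\dim\Sigma\le e-3$.
\end{proof}

\begin{lemma}\label{lem:dimsections}
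Let $|A|$ be a pencil of degree $a$ on $Y$ and let $q\ge1$. The meromorphic sections of $A$ whose polar divisor has degree $q$, taken up to scalars and modulo $H^0(A)$, form a family of dimension at most $\max\{q-1,\ 2q+a-h-1\}$.
\end{lemma}

\begin{proof}
Compactify the total space of $A$ to a ruled surface. A meromorphic section with polar divisor $D$ is a section of this surface with normal bundle $A(2D)$. Scalars and $H^0(A)$ account for three parameters, so the dimension is at most the largest value of $h^0(A(2D))-3$. If $h^1(A(2D))\le1$, then $h^0(A(2D))\le 2q+a-h+2$. Otherwise $h^0(A(2D))\le q+2$ by \eqref{eq:cliff}.
\end{proof}

\section{Base-point-free series on arbitrary curves}\label{sec:bpf}

In this section we show that every curve carries large families of base-point-free series; Propositions~\ref{prop:nets} and~\ref{prop:sections}.

Let $H$ be a line bundle on $X$ and let $m\ge1$. Let $X_m$ be the $m$-th symmetric product and $\mathcal D\subset X\times X_m$ the universal divisor. The direct image $\mathcal F_m$ of $H\otimes\OO_{\mathcal D}(\mathcal D)$ is a vector bundle of rank $m$ on $X_m$. Its fiber at $D$ is the space of principal parts of sections of $H$ with poles bounded by $D$. On this fiber the coboundary map
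\[
\partial:\mathcal F_m\to H^1(H)\otimes\OO_{X_m}
\]
has kernel $H^0(H(D))/H^0(H)$.

For $p=1,2$, let $\FF^p_m\to X_m$ be the bundle of flags $\ell_1\subset\dots\subset\ell_p$ in $\mathcal F_m$ with $\dim\ell_i=i$. Put $z_1=-c_1(\ell_1)$ and $z_2=-c_1(\ell_2/\ell_1)$. Let $Z^p_m(H)\subset\FF^p_m$ be the closed subset where $\partial(\ell_p)=0$. Let $U^p_m(H)\subset Z^p_m(H)$ be the open subset where $D$ is the smallest divisor bounding the poles of the elements of $\ell_p$. Thus:
\begin{itemize}
\item $U^1_m(H)$ parametrizes meromorphic sections of $H$ with polar divisor of degree exactly $m$, up to scalars and modulo $H^0(H)$;
\item $U^2_m(\OO_X)$ parametrizes base-point-free nets of degree $m$, each with a complete flag in its space of sections.
\end{itemize}
As usual, $x$ is the class of $X_{m-1}$ in $X_m$, and $\theta$ is the pull-back of the theta class.

\begin{lemma}\label{lem:vanish}
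Let $i,j\ge0$ satisfy $i+j+p\,h^1(H)=\dim\FF^p_m$. Suppose that for each $m'\le m$ one of the following holds:
\begin{enumerate}[(a)]
\item $\dim U^p_{m'}(H)<j$;
\item $i>m-m'$, and the divisors $D$ occurring in $U^p_{m'}(H)$ are all linearly equivalent.
\end{enumerate}
Then $\int_{\FF^p_m}(z_1\cdots z_p)^{h^1(H)}z_1^j\theta^i=0$.
\end{lemma}

\begin{proof}
The set $Z^p_m(H)$ is the zero locus of a section of $\ell_p^\vee\otimes H^1(H)$. So the top Chern class $(z_1\cdots z_p)^{h^1(H)}$ of this bundle is represented by a cycle supported on $Z^p_m(H)$; Fulton~\cite[14.1]{Fulton}. It is therefore enough to show that $z_1^j\theta^i$ has degree zero on each subvariety $V\subset Z^p_m(H)$ of dimension $i+j$.

A principal part bounded by $D'$ is also bounded by $D'+E$. So on $X_{m'}\times X_{m-m'}$ the pull-back of $\mathcal F_{m'}$ is a subbundle of the pull-back of $\mathcal F_m$, compatibly with $\partial$. This gives morphisms
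\[
\iota_{m'}:\overline{U^p_{m'}(H)}\times X_{m-m'}\to Z^p_m(H),\qquad ((D',\ell_\bullet),E)\mapsto(D'+E,\ell_\bullet),
\]
whose images cover $Z^p_m(H)$. Hence $V$ is the generically finite image of a subvariety of one of these products. By construction $\iota_{m'}^*\ell_1$ is the tautological bundle of the \emph{first factor}, so $\iota_{m'}^*z_1^j=0$ in case (a). In case (b) the map to $\Pic^m(X)$ factors through the second factor, so $\iota_{m'}^*\theta^i=0$. The projection formula finishes the proof.
\end{proof}

We now compute these integrals. Put $d=m+\deg H$ and $u=g-d$. By the residue pairing, $\mathcal F_m$ is dual to the secant bundle of $K_XH^{-1}$. Hence its Segre class is
\[
\textstyle\sum_n S_n=c(\mathcal F_m)^{-1}=(1+x)^{u-1}e^{\theta/(1+x)}
\]
by \cite[VIII, 2.5]{ACGH}. Expanding this, and recalling Poincar\'e's formula, we have for $n\ge0$
\begin{equation}\label{eq:segre}
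S_{u+n}=\sum_{j=0}^n(-1)^j\binom nj\frac{x^j\theta^{u+n-j}}{(u+n-j)!},
\qquad \int_{X_m}x^j\theta^{m-j}=\frac{g!}{(g-m+j)!}.
\end{equation}

\begin{proposition}\label{prop:nets}
Let $d\le g$ and $\rho=3d-2g-6\ge0$. Then for some $d'\le d$ the base-point-free nets of degree $d'$ on $X$ form a family of dimension at least $2[\rho/2]$.
\end{proposition}

\begin{proof}
Take $H=\OO_X$, $m=d$ and $p=2$, so that $\dim\FF^2_d=3d-3=2g+\rho+3$. Put $l=[\rho/2]+2$. A complete flag depends on three parameters. So by Lemma~\ref{lem:vanish} with $j=2l-1$ it suffices to show that
\[
I=\int_{\FF^2_d}z_1^{g+2l-1}z_2^g\,\theta^{\rho+4-2l}\neq0 .
\]
The class $z_2^g$ pushes forward to $S_{u+2}-z_1S_{u+1}$ on $\FF^1_d$. Hence
\[
I=\int_{X_d}(S_{u+2l}S_{u+2}-S_{u+2l+1}S_{u+1})\,\theta^{\rho+4-2l}.
\]
For $n=2,3$ let $\Lambda_n$ be the linear form on $\CC[y_1,\dots,y_n]$ which sends $\prod y_i^{e_i}$ to $\prod 1/(u+e_i)!$. By \eqref{eq:segre},
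\[
I=g!\,\Lambda_3\big(P\cdot(y_3-y_1)(y_3-y_2)\big),\qquad P=(y_2-y_1)^{2l}.
\]
Comparing the coefficients of $T^{2l}$ in $(1-T)^{u+2l}(1+T)^{u+2l}=(1-T^2)^{u+2l}$ gives
\[
\Lambda_2(P)=C_u:=\frac{(-1)^l(2l)!}{l!\,(u+l)!\,(u+2l)!}=(u+l+1)(u+2l+1)\,C_{u+1}.
\]
Clearly $\Lambda_2(y_1y_2P)=C_{u+1}$. Checking on each monomial of degree $2l$, we also find $\Lambda_2((y_1+y_2)P)=2(u+l+1)\Lambda_2(y_1y_2P)$. Therefore
\[
\frac{I}{g!}=\frac{C_u}{(u+2)!}-\frac{2(u+l+1)C_{u+1}}{(u+1)!}+\frac{C_{u+1}}{u!}
=\frac{(l-1)(u+2l+1)}{(u+2)!}\,C_{u+1}\ne0 .\qedhere
\]
\end{proof}

Next let $p=1$ and $h^0(H)=r\ge2$. Assume that $d<g+r$ and that
\[
\sigma:=m+d-g-r\ge1 .
\]
Then $h^1(H)=2m-1-\sigma=\dim\FF^1_m-\sigma$. For $0\le i\le\sigma$ put
\begin{equation}\label{eq:kappa}
\kappa_i=[T^{\sigma+r-i}]\,(1-T)^{m-i}(1+T)^{d-i}.
\end{equation}

\begin{proposition}\label{prop:sections}\hfill
\begin{enumerate}[(a)]
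\item The integral $\int_{\FF^1_m}z_1^{h^1(H)}z_1^{\sigma-i}\theta^i$ is a positive multiple of $\kappa_i$.
\item The numbers $\kappa_0$ and $\kappa_1$ are not both zero.
\item For some $m'\le m$ we have $\dim U^1_{m'}(H)\ge\sigma-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Put $n=\sigma+r-i$, so that $u+n=m-i$. The integral equals $\int_{X_m}S_{m-i}\theta^i$. By \eqref{eq:segre} this is
\[
\sum_j\binom nj\frac{(-1)^j\,g!}{(m-i-j)!\,(g-m+j)!}
=\frac{g!\,n!}{(m-i)!\,(d-i)!}\sum_j(-1)^j\binom{m-i}{j}\binom{d-i}{n-j},
\]
and the last sum is $\kappa_i$.

(b) Write $Q=(1-T)^{m-1}(1+T)^{d-1}=\sum c_jT^j$. From $(1-T^2)Q'=(d-m-(m+d-2)T)Q$ we get
\begin{equation}\label{eq:recurrence}
jc_j+(m+d-j)c_{j-2}=(d-m)c_{j-1}.
\end{equation}
Let $n=\sigma+r=m+d-g$. Then $\kappa_0=c_n-c_{n-2}$ and $\kappa_1=c_{n-1}$. If both vanish, \eqref{eq:recurrence} with $j=n$ gives $c_{n-2}=c_{n-1}=0$. Since $m+d-j>0$ for $j\le n$, descending induction gives $c_0=0$, which is false.

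(c) Otherwise Lemma~\ref{lem:vanish} and (a) would give $\kappa_0=\kappa_1=0$.
\end{proof}

\section{Curves which cover no irrational curve}\label{sec:severi}

In this section we prove part (a) of the Main Theorem. We look for simple series of the form $|(r-1)g^1_k+D|$, where $k=\gon(X)$. For $k=4$ these are the series of type 3 of Coppens--Martens~\cite{CM00}.

\begin{theorem}\label{thm:a}
Suppose that $X$ is not hyperelliptic and has no covering map onto a curve of positive genus. Then $s_X(r)\le g+r-[g/(r+1)]$ for all $r\ge2$.
\end{theorem}

\begin{proof}
Put $t=[g/(r+1)]$ and $d=g+r-t$, and suppose that $s_X(r)>d$. Then $t\ge1$, and $k=\gon(X)\ge4$ by Lemma~\ref{lem:trigonal}. By the existence theorem $X$ has a $g^r_d$. It is not simple, so it maps $X$ with degree at least $k$ onto a rational curve of degree at least $r$. Hence $d\ge rk$.

Let $\pi:X\to\PP^1$ have degree $k$. By the hypothesis and the minimality of $k$, there is no field strictly between $\CC(\PP^1)$ and $\CC(X)$. Put
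\[
H=\pi^*\OO(r-1),\qquad m=d-(r-1)k=qk+c\quad(q\ge1,\ 0\le c<k).
\]
Every meromorphic section of $H$ with polar divisor of degree at most $m$ is pulled back from $\PP^1$. Indeed, otherwise it would span, together with $\pi^*H^0(\OO(r-1))$, a simple series of dimension $r$ and degree at most $d$. It follows that $h^0(H)=r$. It also follows that, for $m'\le m$, the set $U^1_{m'}(H)$ is empty unless $m'=q'k$ with $1\le q'\le q$. In that case it has dimension at most $2q'-1$, and its divisors all lie in $|\pi^*\OO(q')|$.

We have $\sigma=m-t$. Since $d\ge r(t+1)$, we get $r\sigma\ge(r-1)(m-k)+r$. Thus
\begin{equation}\label{eq:sigma}
\sigma\ \ge\ 1+\frac{r-1}{r}\big((q-1)k+c\big)\ \ge\ 2q-1+\frac{(q-1)(k-4)+c}{2}.
\end{equation}
By Lemma~\ref{lem:vanish} and Proposition~\ref{prop:sections}(a),
\begin{equation}\label{eq:kappazero}
\kappa_i=0\quad\text{if }\ 0\le i\le\sigma-2q\quad\text{or}\quad c<i\le\sigma-2q+2 .
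\end{equation}
If $\sigma\ge2q+1$, or if $\sigma=2q$ and $c=0$, this contradicts Proposition~\ref{prop:sections}(b). By \eqref{eq:sigma} we are left with two possibilities:
\[
\sigma=2q-1,\ c=0,\ \kappa_1=0;\qquad\text{or}\qquad \sigma=2q,\ c\in\{1,2\},\ \kappa_0=0 .
\]

\emph{Case 1: $q=1$ and $c\le1$.} Here $\sigma=c+1$, and $\kappa_{c+1}=0$ by \eqref{eq:kappazero}. On the other hand, $\kappa_{c+1}=\sum_j(-1)^jb_j$ by \eqref{eq:kappa}, where
\[
b_j=\binom{k-1}{j}\binom{rk-1}{r-j},\qquad
\frac{b_{j+1}}{b_j}=\frac{(k-1-j)(r-j)}{(j+1)(rk-r+j)} .
\]
So $b_0=b_1$, $b_2>0$, and the later terms decrease strictly until they vanish. Hence $\kappa_{c+1}>0$, a contradiction.

If $r\ge3$, the first inequality in \eqref{eq:sigma} gives $\sigma\ge2q-1+\frac23(q-1+c)$, which leaves only Case 1. So let $r=2$. Then
\[
\kappa_i=[T^{\sigma+2-i}](1-T^2)^{m-i}(1+T)^k,
\]
and by \eqref{eq:sigma} the following three cases remain.

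\emph{Case 2: $k=4$.} Put $(M,n)=(4q-1,q)$ if $c=0$, and $(M,n)=(4q+c,q+1)$ otherwise, so that $4n-3\le M\le4n-1$. The number which should vanish is
\[
[T^{2n}](1-T^2)^M(1+T)^4=(-1)^n\binom{M}{n-1}\Big(\frac{M-n+1}{n}-6+\frac{n-1}{M-n+2}\Big).
\]
The last factor is at most $3-6+1<0$.

\emph{Case 3: $(q,c)=(1,2)$.} Then
\[
\kappa_0=\binom k4-(k+2)\binom k2+\binom{k+2}2=\frac{(k+1)(k^3-19k^2+30k+24)}{24}.
\]
This is not zero, because the cubic has no root modulo $7$.

\emph{Case 4: $(k,q,c)=(5,2,1)$.} Then $\kappa_0=[T^6](1-T^2)^{11}(1+T)^5=330$.

Each case gives a contradiction.
\end{proof}

\section{Covers of irrational curves}\label{sec:covers}

We now allow arbitrary coverings. The next proposition shows that a curve which exceeds Severi's bound by a large amount has a covering of small degree.

\begin{proposition}\label{prop:cover}
Suppose that $k=\gon(X)\ge4$. Let $d<s_X(2)$, and assume that $\rho=3d-2g-6\ge5$. Then there is a covering $f:X\to Y$ of degree $n$ onto a curve of genus $h\ge1$ such that one of the following holds:
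\begin{enumerate}[(a)]
\item $\rho\le d/n+4$;
\item $n=2$ and $h-\gon(Y)\le g+2-d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Note that $d\le g$, and that no net of degree at most $d$ is simple.

Assume first that $d<2k$. A base-point-free net of degree $d'\le d$ is the pull-back, under a covering $X\to Y$ of some degree $n$, of a simple base-point-free net of degree $e=d'/n$ on $Y$. We have $2\le e<2k/n\le2\gon(Y)$; in particular $Y$ is not rational. The field $\CC(X)$ has only countably many subfields of positive genus: those of genus at least two are finite in number by de Franchis' theorem, and those of genus one come from quotients of the Jacobian. Since $\CC$ is uncountable, Proposition~\ref{prop:nets} shows that the nets coming from a single $Y$ and a single $e$ form a family of dimension at least $\rho-1$. By Lemma~\ref{lem:dimnets} we get $\rho-1\le e-2$, and (a) holds.

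Assume now that $d\ge2k$. Let $\pi:X\to\PP^1$ have degree $k$, and put $H=\pi^*\OO(1)$ and $m=d-k\ge k$. Then $h^0(H)=2$, and $\sigma=m+d-g-2$ satisfies
\begin{equation}\label{eq:rhosigma}
\rho=2\sigma-2-(m-k).
\end{equation}
In particular $\sigma\ge1$. By Proposition~\ref{prop:sections}(c), some $U^1_{m'}(H)$ with $m'\le m$ has dimension at least $\sigma-1$. Each of its members spans with $H^0(H)$ a net which is not simple. So each member is pulled back from a curve $Y$ in a factorization $X\to Y\to\PP^1$ of $\pi$, where $X\to Y$ has degree $n\ge2$. There are finitely many such factorizations. In each of them $Y\to\PP^1$ has degree $a=k/n=\gon(Y)$, by the minimality of $k$. By Lemma~\ref{lem:dimsections}, one of them satisfies
\begin{equation}\label{eq:max}
\sigma\le\max\Big\{\frac mn,\ \frac{2m}{n}+a-h\Big\}.
\end{equation}

If $h=0$, then $n=k$ and $\sigma\le2m/k+1$. So \eqref{eq:rhosigma} gives $\rho\le4-(1-4/k)(m-k)\le4$, contrary to the assumption. Hence $h\ge1$.

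Since $m/n\ge a$ and $h\ge2a-3$, we have $\sigma\le2m/n-a+3$ by \eqref{eq:max}. Then \eqref{eq:rhosigma} gives
\[
\rho\le\frac dn+4-\Big(1-\frac3n\Big)(m-k),
\]
which proves (a) if $n\ge3$. Finally let $n=2$. If $\sigma\le m/2$, then $\rho\le k-2\le d/2$, and (a) holds. Otherwise $\sigma\le m+a-h$ by \eqref{eq:max}, and this is (b).
\end{proof}

Let $\nu\ge2$ and $d=s_X(2)-1$. Since $4(3-1/\nu)\ge10$, we have the implication
\begin{equation}\label{eq:nu}
s_X(2)>\frac{2\nu}{3\nu-1}\,g+5\quad\Longrightarrow\quad 3d-2g-6>\frac d\nu+4 .
\end{equation}

\begin{theorem}\label{thm:b}
Let $\nu\ge3$. Suppose that $X$ is not hyperelliptic, and that every covering from $X$ onto a curve of positive genus has degree at least $\nu$. Then $s_X(2)\le\frac{2\nu}{3\nu-1}g+5$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:trigonal} we may assume that $\gon(X)\ge4$. If the bound failed, Proposition~\ref{prop:cover} would apply to $d=s_X(2)-1$. Its conclusion (a) is excluded by \eqref{eq:nu}, and (b) is excluded by the hypothesis.
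\end{proof}

\section{Curves without plane models of small degree}

In this section we prove part (c) of the Main Theorem. For a double covering $f:X\to Y$ we have $f_*\OO_X=\OO_Y\oplus B^{-1}$, where $B$ has degree $b=g-2h+1$. There is an anti-invariant section $w$ of $f^*B$ whose square is the section $\beta\in H^0(B^2)$ defining the branch divisor. We first check that Shin's lower bound is attained in the range which we need.

\begin{lemma}\label{lem:exact}
Let $f:X\to Y$ be a double covering with $h\ge1$ and $g\ge5h+1$. Then $s_X(2)=b+a$, where $a=\gon(Y)$.
\end{lemma}

\begin{proof}
The lower bound is due to Shin~\cite{Shin} for $h\ge2$, and can be seen as follows. If $V\subset H^0(L)$ is a simple net, then $\wedge^2V\to H^0(\det f_*L)$ defines the map which sends $y\in Y$ to the line through the images of the two points over $y$. This map is not constant, so $\deg L-b=\deg f_*L\ge a$.

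For the upper bound, let $\pi:Y\to\PP^1$ have degree $a$ and put $A=\pi^*\OO(1)$. Let $E$ be either zero or one branch point, so that $b-a-\deg E$ is even. Write $\beta=\eta\beta'$, where $\eta\in H^0(\OO(E))$ defines $E$. Since $b-a\ge2h+1$, the square roots $N$ of $BA^{-1}(-E)$ have degree at least $h$. No translate of the theta divisor contains all $2$-torsion points, because the theta group acts irreducibly on the base-point-free system $|2\Theta|$. So we can choose $N$ with $H^1(N(-E))=0$. Then $N$ is non-special, and it has a section $\mu\neq0$ which does not vanish on $E$.

As $H^1(N)=0$, the space $H^0(NA)$ surjects onto its restriction to every fiber of $\pi$. In particular $|NA|$ is base-point-free. Let $y\in Y$ be general, and let $\lambda$ be a general section of $NA$ vanishing at $y$. Then $\lambda$ and $\mu$ have no common zero, and $y$ is the only zero of $\lambda$ in its fiber. Consider the map
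\[
\Phi:H^0(N^2A)\oplus H^0(N^2)\oplus H^0(N^2A^2(E))\to H^0(B^2(-E))
\]
given by $\Phi(\alpha,\gamma,\delta)=\eta\alpha^2-\gamma\delta$. It vanishes at $v_0=(\lambda\mu,\mu^2,\eta\lambda^2)$. Since $NA$ and $N$ are non-special, the Koszul sequences of the pairs $(\mu^2,\eta\lambda)$ and $(\mu,\lambda)$ give
\begin{align*}
H^0(B^2(-E))&=\mu^2H^0(N^2A^2(E))+\eta\lambda H^0(N^3A),\\
H^0(N^3A)&=\mu H^0(N^2A)+\lambda H^0(N^2).
\end{align*}
So $\Phi$ is a submersion at $v_0$. Hence there are points $(\alpha,\gamma,\delta)$ arbitrarily close to $v_0$ with $\eta\alpha^2-\gamma\delta=\varepsilon^2\beta'$ for some $\varepsilon\ne0$.

The meromorphic section $\varphi=(\eta\alpha+\varepsilon w)/(\eta\gamma)$ of $f^*A$ has minimal equation
\[
\eta\gamma\varphi^2-2\eta\alpha\varphi+\delta=0
\]
over $Y$. By Gauss' lemma its polar divisor has degree at most $\deg N^2(E)=b-a$. So $\varphi$ and $f^*H^0(A)$ span a net of degree at most $b+a$.

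It remains to see that this net is simple. Take a small disc around $\pi(y)$ over which $\pi\circ f$ is unramified. If $(\alpha,\gamma,\delta)$ is close enough to $v_0$, then over this disc $\gamma$ has no zero, while $\delta$ has a zero $y'$ on the sheet through $y$ and no zero on the other sheets. The two values of $\varphi$ over $y'$ are distinct and have product zero. So $\varphi$ vanishes at exactly one point of an unramified fiber of $\pi\circ f$, and the net is simple.
\end{proof}

The condition $s_X(2)>\frac45g+5$ is equivalent to $g\ge5t+16$, where $t=g+2-s_X(2)$. So the following theorem completes the proof of the Main Theorem.

\begin{theorem}\label{thm:c}
Let $t\ge0$ and $g\ge5t+16$. Then $s_X(2)=g+2-t$ if and only if $X$ is a double cover of a curve $Y$ of genus $h$ with $2h+1-\gon(Y)=t$.
\end{theorem}

\begin{proof}
Suppose that $X$ is such a double cover. Then $h\le t$, since $\gon(Y)\le h+1$. If $h\ge1$, Lemma~\ref{lem:exact} gives $s_X(2)=g+2-t$. If $h=0$, then $t=0$, and $s_X(2)=g+2$ because no special series on a hyperelliptic curve is simple.

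Conversely, suppose that $s_X(2)=g+2-t$. The hyperelliptic case has just been treated, and $\gon(X)\ne3$ by Lemma~\ref{lem:trigonal}. Apply \eqref{eq:nu} with $\nu=2$, and Proposition~\ref{prop:cover} with $d=g+1-t$. We get a double covering $f:X\to Y$ with $h\ge1$ and $h-a\le t+1$. Since $h\ge2a-3$, we have $h\le2t+5$. Consequently
\begin{equation}\label{eq:ab}
b=g+1-2h\ge t+7,\qquad a+b=g+1-h-(h-a)\ge2t+11 .
\end{equation}

Let $D$ be an effective divisor on $Y$ such that $|B(D)|$ is simple. The bundle $L=f^*(B(D))$ has the anti-invariant section $w$, so $|L|$ is simple too. Moreover $h^1(L)\ge h^1(\OO_Y(D))\ge h-\deg D$. By \eqref{eq:project},
\begin{equation}\label{eq:hD}
h-\deg D\le t .
\end{equation}
Lemma~\ref{lem:addpoints} now gives $h-h^1(B)\le t+3$, that is, $h^0(B)\ge b-t-2\ge5$. If $h^1(B)\ge2$, then \eqref{eq:cliff} gives $a+b\le2t+9$, contrary to \eqref{eq:ab}. Hence $h^1(B)\le1$ and $h\le t+4$.

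It follows that $b\ge5t+17-2h\ge2h+1$, so $B$ is very ample. Taking $D=0$ in \eqref{eq:hD}, we get $h\le t$. Thus Lemma~\ref{lem:exact} applies and gives $g+2-t=b+a$. This means that $t=2h+1-a$.
\end{proof}

\end{document}
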